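\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{co}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newcommand{\Rn}{{\mathbb R}^n}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ha}{{\cal H}^1}
\newcommand{\ep}{\varepsilon}
\newcommand{\W}{{\cal W}}
\newcommand{\A}{{\cal A}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\title{{\bf The Kato--Rosenblum theorem for normal operators, and symmetrization of kernels.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For two normal operators, or two commuting self-adjoint tuples, with trace class difference, we prove that wave operators exist and are complete on the part of the spectrum which is absolutely continuous with respect to length. Scattering can take place only along Lipschitz graphs of Besov class $B^1_{1,1}$, and every such graph can carry it.
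\end{abstract}

\section{Introduction.}

Our subject is the scattering theory of trace class perturbations of an $n$-tuple $\tau=(T_1,\dots,T_n)$, $n\ge2$, of commuting bounded self-adjoint operators on a separable Hilbert space $H$. For $n=2$ such a tuple is the same thing as a normal operator. Let $E$ be the joint spectral measure, write $\mu_v=\langle E(\cdot)v,v\rangle$, and set
$$H_{ac}(\tau)=\{v\in H:\ \mu_v(S)=0\ \mbox{ whenever }\ \Ha(S)=0\},$$
where $\Ha$ is one-dimensional Hausdorff measure, or length, in $\Rn$.

For two self-adjoint operators $T,T'$ with trace class difference, the theorem of Kato and Rosenblum says that $e^{itT'}e^{-itT}$ converges strongly on the absolutely continuous subspace of $T$ as $t\to\pm\infty$ (see \cite{K}, Chapter X). Carey and Pincus \cite{CP} classified self-adjoint operators up to unitary equivalence modulo the trace class. For tuples, Voiculescu \cite{V1}, \cite{V2} showed that the Lebesgue absolutely continuous part is stable under perturbations in the Lorentz ideal ${\cal C}_n^-$, and that for $n\ge3$ all generalized wave operators exist and coincide (see also \cite{X} and \cite{BV}). David and Voiculescu \cite{DV} treated the ideals ${\cal C}_p^-$ and measures of growth $r^p$ for $p>1$. The endpoint $p=1$, which is the trace class, is excluded there and in \cite{V4}. As Voiculescu points out in \cite{V3}, Section 7, this theory has not produced the Kato--Rosenblum theorem even for one operator. Thus the question remained of what the Kato--Rosenblum theorem for normal operators should be.

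We answer this question here. By a {\em Besov graph} we mean an isometric copy of the graph of a compactly supported Lipschitz map $\varphi:\R\to\R^{n-1}$ such that
\begin{equation}\label{besov}
\iint\frac{|\varphi(t+h)-2\varphi(t)+\varphi(t-h)|}{h^2}\,dt\,dh<\infty .
\end{equation}
Let $H_0(\tau)$ consist of those $v\in H_{ac}(\tau)$ for which $\mu_v$ vanishes on every Besov graph. It contains the purely unrectifiable part of $H_{ac}(\tau)$. For $e\in\Rn$ put $e\cdot\tau=\sum e_jT_j$.

\medskip
{\bf Theorem.} {\em Let $\tau$ and $\tau'$ be commuting $n$-tuples on $H$ such that each $T_j-T_j'$ is of trace class.

{\rm (a)} For almost every unit vector $e$ there is a unitary operator $W_e$ from $H_{ac}(\tau)$ onto $H_{ac}(\tau')$ such that $W_eT_j=T_j'W_e$ for all $j$ and
\begin{equation}\label{wave}
\lim_{R\to\infty}\frac1R\int_0^R\|e^{ite\cdot\tau'}e^{-ite\cdot\tau}v-W_ev\|^2\,dt=0,\qquad v\in H_{ac}(\tau).
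\end{equation}

{\rm (b)} On $H_0(\tau)$ all the $W_e$ agree with one isometry $W$. If $v\in H_0(\tau)$ and $u_m$ are Borel functions of modulus one which tend to $0$ weak$^*$ in $L^\infty(\mu_v)$, then $u_m(\tau')^*u_m(\tau)v\to Wv$ in norm.

{\rm (c)} Given $\tau$ and $v\in H_{ac}(\tau)\setminus H_0(\tau)$, one can choose $\tau'$ and $u_m$ as above so that $u_m(\tau')^*u_m(\tau)v$ diverges.}

\medskip
In particular the scattering operator $W_{-e}^*W_e$ is the identity on $H_0(\tau)$. The subspace $H_{ac}(\tau)$ cannot be enlarged, since by \cite{V1} a trace class perturbation makes $\tau$ diagonal on its complement. Note that (a) is not contained in the classical theorem for the pair $e\cdot\tau$, $e\cdot\tau'$. If the spectral measure is length on the four corner Cantor set, then $e\cdot\tau$ has purely singular spectrum for almost every $e$, while $H_0(\tau)=H$.

The Theorem also extends the Carey--Pincus classification to tuples without discrete spectrum.

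\begin{co}\label{class}
Suppose that neither $\tau$ nor $\tau'$ has an isolated joint eigenvalue of finite multiplicity. There is a unitary $U$ with all $UT_jU^*-T_j'$ of trace class if and only if $\tau$ and $\tau'$ have the same joint spectrum and their restrictions to $H_{ac}(\tau)$ and $H_{ac}(\tau')$ are unitarily equivalent. In that case the trace norms can be made arbitrarily small.
\end{co}

The proof has two steps. The first provides a substitute for the Hilbert transform. We write $x_j$ for multiplication by the $j$-th coordinate.

\begin{teo}\label{comm}
Let $\mu$ be a compactly supported positive measure on $\Rn$ with $\mu(B(x,r))\le\theta r$ for all $x$ and $r$. There are operators $X_1,\dots,X_n$ on $L^2(\mu)$ with $\|X_j\|\le C\theta$ and
\begin{equation}\label{eqcomm}
\sum_{j=1}^n[x_j,X_j]=\langle\,\cdot\,,1\rangle\,1 .
\end{equation}
\end{teo}

The use of (\ref{eqcomm}) in perturbation theory is due to Voiculescu \cite{V1}, \cite{V2}. Its natural solution is the operator with kernel $(x-y)/|x-y|^2$, but this operator is unbounded on the four corner Cantor set. Our tool for finding another one is the symmetrization of kernels, which goes back to Melnikov \cite{Me} (see also \cite{MV}). We use it as Mateu, Prat and Verdera do in \cite{MPV}: the symmetrized kernel is estimated in terms of the largest side of the triangle, and this bounds an $L^2$ norm by a positive potential. In our case the potential is a conical energy, of the kind studied in \cite{MO} and \cite{CT}. Where this energy is large, the measure lies in several directions, and we use those directions to correct the kernel.

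The second step shows that, off Besov graphs, the kernel of $T_j-T_j'$ vanishes on the diagonal. Together with Theorem \ref{comm} this yields the wave operator.

Section 2 contains the symmetrization estimate and an outline of the first step. Theorem \ref{comm} is proved in section 3, and the Theorem and its corollary in section 4.

Unless otherwise stated, $C$ and the constants implicit in $\lesssim$ and $\approx$ depend only on $n$. The trace norm is $\|\cdot\|_1$.

\section{Preliminaries.}
\subsection{Symmetrization of kernels.}

Here and in section 3, $\mu$ is a compactly supported measure with bounded density with respect to Lebesgue measure, and $\mu(B(x,r))\le r$ for all $x,r$. No constant will depend on the bound for the density. We write $\|\cdot\|$ for the norm of $L^2(\mu)$ and for the operator norm. The maximal operator $Mf(x)=\sup_r r^{-1}\int_{B(x,r)}|f|\,d\mu$ is bounded on $L^2(\mu)$, and
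\begin{equation}\label{max}
\int_{|x-y|\ge r}\frac{|f(y)|}{|x-y|^2}\,d\mu(y)\lesssim\frac{Mf(x)}r,\qquad M1\le1 .
\end{equation}

A {\em kernel} is a Borel function $K(x,y)$ with values in $\Rn$ such that $|x-y||K(x,y)|$ is bounded. Since $n\ge2$, the integral $Kf(x)=\int K(x,y)f(y)\,d\mu(y)$ defines a bounded operator, and only the size of its norm is in question. A function of $(x,y)$ is {\em standard} if it is locally Lipschitz off the diagonal, is bounded by $C|x-y|^{-1}$, and has gradient bounded by $C|x-y|^{-2}$.

We need the $T(1)$ theorem for non-doubling measures (\cite{NTV}; \cite{T}, Chapter 9) in the following form. Let $K$ be standard and antisymmetric, and let $K_\ep$ be its restriction to $|x-y|>\ep$. If $\int_D|K_\ep1_D|^2d\mu\le B\mu(D)$ for all cubes $D$ and all $\ep>0$, then $\|K\|\le C(B)$.

For antisymmetric $K$, symmetrization gives
\begin{equation}\label{sym}
3\int_D|K1_D|^2\,d\mu=\iiint_{D^3}p_K(x,y,z)\,d\mu(x)\,d\mu(y)\,d\mu(z),
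\end{equation}
where
$$p_K=K(x,y)\cdot K(x,z)+K(y,z)\cdot K(y,x)+K(z,x)\cdot K(z,y).$$
Let $L(x,y,z)$ be the largest side of the triangle. If $K$ is also standard, then
\begin{equation}\label{pL}
|p_K(x,y,z)|\lesssim L(x,y,z)^{-2}.
\end{equation}
Indeed, take $xy$ to be the shortest side and write $p_K=K(x,y)\cdot(K(x,z)-K(y,z))+K(z,x)\cdot K(z,y)$.

Put $c=1/(4\sqrt n)$. For $1\le i\le n$ fix smooth even functions $\psi_i,\vartheta_i:\Rn\setminus\{0\}\to[0,1]$, homogeneous of degree $0$, such that
\begin{itemize}
\item $\psi_i(z)=1$ for $|z_i|\le c|z|$, and $\psi_i(z)=0$ for $|z_i|\ge2c|z|$;
\item $\vartheta_i(z)=0$ for $|z_i|\le c|z|/2$, and $\vartheta_i(z)=1$ for $|z_i|\ge c|z|$.
\end{itemize}
With ${\bf e}_i$ the $i$-th coordinate vector, set
$$k_i(z)=\vartheta_i(z)\frac{{\bf e}_i}{z_i}+(1-\vartheta_i(z))\frac z{|z|^2},\qquad w_i(z)=\frac{\psi_i(z)}{|z|}.$$
Then $z\cdot k_i(z)=1$, and $k_i(z)={\bf e}_i/z_i$ wherever $\psi_i(z)<1$. The symmetrization of ${\bf e}_i/(x_i-y_i)$ vanishes identically.

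As in the work of Nazarov, Treil and Volberg, we truncate at a variable radius. A {\em scale function} is a bounded function $\Phi:\Rn\to[0,\infty)$ with Lipschitz constant at most $\eta=10^{-3}$. For $x\ne y$ put
$$\chi_\Phi(x,y)=\min\Big\{1,\Big(\frac{|x-y|}{\Phi(x)+\Phi(y)}-1\Big)_+\Big\},$$
with value $1$ if the denominator vanishes. This function is symmetric and decreasing in $\Phi$. It equals $0$ for $|x-y|\le\Phi(x)$ and $1$ for $|x-y|\ge5\Phi(x)$, and $|\nabla\chi_\Phi|\lesssim|x-y|^{-1}$.

\begin{lemma}\label{symlemma}
Let $\Psi\le\Phi$ be scale functions and $\chi=\chi_\Psi-\chi_\Phi$. Suppose that
$$\int\chi(x,y)\,w_i(x-y)\,d\mu(y)\le A,\qquad x\in\Rn .$$
Then the kernel $K(x,y)=\chi(x,y)k_i(x-y)$ satisfies $\|K\|\le C(A)$.
\end{lemma}

{\em Proof.} Replacing $\Psi,\Phi$ by $\max(\Psi,\ep),\max(\Phi,\ep)$ turns $\chi$ into $\chi1_{|x-y|>\ep}$, except on the set $\ep<|x-y|<5\ep$. This changes $A$ by at most $5$, and produces $K_\ep$ up to an operator of norm at most $C$. By the $T(1)$ theorem and (\ref{sym}), it is therefore enough to prove that $\iiint_{D^3}|p_K|\lesssim(1+A)\mu(D)$.

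Order the points so that $|x-y|\le r\le|y-z|$, where $r=|x-z|$. If $r>6\Phi(x)$, then $K(x,z)=K(y,z)=0$. If $r\le\Psi(x)/2$, then $K(x,y)=K(x,z)=0$. In both cases $p_K=0$. By (\ref{pL}) and (\ref{max}), for fixed $x$ the integral of $|p_K|$ in $y,z$ is at most $C$ over each of the sets
$$\{\Phi(x)/4\le r\le6\Phi(x)\},\qquad\{|x-y|\le6\Psi(x),\ r>\Psi(x)/2\}.$$

There remain the triangles with $6\Psi(x)<|x-y|\le r<\Phi(x)/4$. For these, $\chi=1$ on all three sides, and so $p_K=0$ unless $\psi_i=1$ on some side. Hence
$$|p_K|\lesssim L^{-2}\sum\chi(u,v)\psi_i(u-v),$$
the sum being over the sides $uv$. The integral of $L^{-2}$ with respect to the third vertex is $\lesssim|u-v|^{-1}$. These triangles therefore contribute at most $CA\mu(D)$. \qed

\subsection{The scheme of the proof of Theorem \ref{comm}.}

In section 3 we prove the following.

\begin{prop}\label{kernel}
For $\mu$ as in section 2.1 there is a kernel $X$ with $\|X\|\le C$ and $(x-y)\cdot X(x,y)=1$ for distinct $x,y$ in the support of $\mu$.
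\end{prop}

This implies Theorem \ref{comm}. Dividing $\mu$ by $\theta$ we may take $\theta=1$. Let $\rho_\ep$ be a smooth probability density supported in $B(0,\ep)$. The proposition applies to $\mu_\ep=\mu*\rho_\ep$, and the components $X_j^\ep$ of its kernel satisfy (\ref{eqcomm}) on $L^2(\mu_\ep)$. The operator
$$Jf=\frac{(f\mu)*\rho_\ep}{\mu*\rho_\ep}$$
is a contraction from $L^2(\mu)$ to $L^2(\mu_\ep)$, with $J^*1=1$ and $\|x_jJ-Jx_j\|\le\ep$. So the operators $J^*X_j^\ep J$ satisfy (\ref{eqcomm}) up to an error of norm $C\ep$. Take a weak limit.

To prove the proposition we divide the scales into generations, stopping when the conical energies reach a fixed level. Lemma \ref{symlemma} gives a bounded kernel for each generation. These kernels are not almost orthogonal, because they do not annihilate constants. However, we may add to them any kernel perpendicular to $x-y$. The previous generation contains mass in enough directions to cancel their action on constants in this way, up to a small error which is passed one generation up. The Cotlar--Stein lemma then applies.

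\section{The commutator equation.}

\begin{lemma}\label{stop}
For each scale function $\Phi$ and each $i$ there is a scale function $\Psi\le\Phi$ such that
$$I(x)=\int(\chi_\Psi-\chi_\Phi)(x,y)\,w_i(x-y)\,d\mu(y)$$
satisfies $I(x)\le C$ for all $x$, and $I(x)\ge1$ whenever $\Psi(x)>0$.
\end{lemma}

{\em Proof.} The function ${\cal E}(x,r)=\int_{|x-y|>r}w_i(x-y)\,d\mu(y)$ is continuous and non-increasing in $r\ge0$. Since $w_i(x-y)$ is standard, (\ref{max}) gives a constant $C_0$ such that
\begin{equation}\label{stab}
|{\cal E}(x,r)-{\cal E}(x',r')|\le C_0\qquad\mbox{if }\ r/5\le r'\le5r,\quad|x-x'|\le r/\eta .
\end{equation}
Put $A=3C_0+1$. Choose $\rho(y)\ge0$ with ${\cal E}(y,\rho(y))-{\cal E}(y,\Phi(y))=A$ if this is possible, and put $\rho(y)=0$ otherwise. By (\ref{stab}), $\rho\le\Phi/5$. Define
$$\Psi(x)=\sup_y\,(\rho(y)-\eta|x-y|).$$
This is a scale function and $\rho\le\Psi\le\Phi$. Hence
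$$I(x)\le{\cal E}(x,\rho(x))-{\cal E}(x,5\Phi(x))\le A+C_0.$$

If $\Psi(x)>0$, choose $y$ with $\rho(y)-\eta|x-y|>\Psi(x)/2$. Then $|x-y|\le\rho(y)/\eta$, $\Psi(x)\le2\rho(y)$ and $|\Phi(x)-\Phi(y)|\le\Phi(y)/5$. Using (\ref{stab}) three times,
$$I(x)\ge{\cal E}(x,10\rho(y))-{\cal E}(x,\Phi(x))\ge{\cal E}(y,\rho(y))-{\cal E}(y,\Phi(y))-3C_0=1 .\eqno\qed$$

\medskip
{\bf The generations.} Let $0<\delta\le10^{-3}$, to be fixed in Lemma \ref{transfer}. Constants do not depend on $\delta$ unless we say so. Let $\Phi_0$ be a constant larger than the diameter of the support of $\mu$. Given $\Phi_m$, put $\Theta_0=\Phi_m$, and obtain $\Theta_i$ from $\Theta_{i-1}$ by Lemma \ref{stop} with index $i$, for $i=1,\dots,n$. Set $\Phi_{m+1}=\delta\Theta_n$ and
\begin{align*}
R_m(x,y)&=\sum_{i=1}^n(\chi_{\Theta_i}-\chi_{\Theta_{i-1}})\,k_i(x-y)+(\chi_{\Phi_{m+1}}-\chi_{\Theta_n})\frac{x-y}{|x-y|^2},\\
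L_m(x,y)&=\sum_{i=1}^n(\chi_{\Theta_i}-\chi_{\Theta_{i-1}})\,w_i(x-y).
\end{align*}
Both are standard. By Lemma \ref{symlemma}, and Schur's test for the last term, $\|R_m\|\le C(\delta)$. The function $L_m$ is symmetric and non-negative, $\int L_m(x,y)\,d\mu(y)\le C$, and $L_m(x,y)$ vanishes unless
\begin{equation}\label{suppL}
\Phi_{m+1}(x)/\delta<|x-y|<5\Phi_m(x).
\end{equation}
If $\Phi_{m+1}(x)>0$, each of the $n$ terms of $L_m(x,\cdot)$ has integral at least $1$. On the other hand $\sum_mL_m\le|x-y|^{-1}$, whose integral in $y$ is bounded because $\mu$ has bounded density. Therefore $\Phi_N\equiv0$ for some $N$, and
\begin{equation}\label{total}
(x-y)\cdot\sum_{m<N}R_m(x,y)=\chi_{\Phi_N}(x,y)-\chi_{\Phi_0}(x,y)=1
\end{equation}
for distinct $x,y$ in the support of $\mu$.

Choose a maximal disjoint family of balls $B(x_Q,\ell_Q/4)$ with $\ell_Q=\Phi_m(x_Q)>0$, and let $\W_m$ be the family of the balls $Q=B(x_Q,10\ell_Q)$. On $2Q$ the function $\Phi_m$ is within $2\%$ of $\ell_Q$, so the balls $2Q$ have bounded overlap. The balls $B(x_Q,0.6\ell_Q)$ cover $\{\Phi_m>0\}$. Take a partition of unity $\phi_Q$ on this set, with $\phi_Q$ supported in $B(x_Q,\ell_Q)$ and $|\nabla\phi_Q|\lesssim1/\ell_Q$. If $j>m$ and $P\in\W_j$ meets $Q\in\W_m$, then
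\begin{equation}\label{nest}
\ell_P\le2\delta^{j-m}\ell_Q\quad\mbox{ and }\quad P\subset2Q .
\end{equation}

We measure oscillation in generation $j$ by
$$O_j(f)^2=\sum_{P\in\W_j}\inf_a\int_P|f-a|^2\,d\mu,$$
where $a$ runs over constants. Clearly $O_j(f)\lesssim\|f\|$. Suppose that $Q\in\W_m$, that $|u|+\ell_Q|\nabla u|\le1$ on $2Q$, and that $ug$ vanishes off $Q$. Comparing $u$ with $u(x_P)$ on each $P$ and using (\ref{nest}), we get
\begin{equation}\label{prod}
O_j(ug)\lesssim O_j(g)+2^{m-j}\|g\|,\qquad j>m .
\end{equation}

Let $\A_m$ be the space of antisymmetric kernels which vanish unless $|x-y|<6\Phi_m(x)$. For $K\in\A_m$ let $\|K\|_{(m)}$ be the least $B$ such that, for all $f$,
$$\|Kf\|\le B\|f\|\quad\mbox{ and }\quad O_j(Kf)\le B\,2^{m-j}\|f\|,\quad j>m .$$
Then $\A_m\subset\A_{m-1}$ and $\|K\|_{(m-1)}\lesssim\|K\|_{(m)}$. Moreover
\begin{equation}\label{Rm}
R_m\in\A_m,\qquad\|R_m\|_{(m)}\le C(\delta).
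\end{equation}
Only the case $j\ge m+2$ needs proof. If $x\in P\in\W_j$, then $R_m(x,y)-R_m(x_P,y)$ vanishes for $|x-y|\le\Phi_{m+1}(x)/2$ and is $\lesssim\ell_P|x-y|^{-2}$ elsewhere. So (\ref{max}) gives $|R_mf(x)-R_mf(x_P)|\lesssim\delta^{j-m-1}Mf(x)$, as required.

The next lemma is the main point of this section.

\begin{lemma}\label{transfer}
One can fix $\delta=\delta(n)$ so that the following holds. For $m\ge1$ and $K\in\A_m$ there are $X,K'\in\A_{m-1}$ with
$$(x-y)\cdot(K-X-K')(x,y)=0,\qquad X1=0,$$
$$\|X\|_{(m-1)}\le C\|K\|_{(m)},\qquad\|K'\|_{(m-1)}\le\tfrac12\|K\|_{(m)} .$$
\end{lemma}

{\em Proof.} Assume $\|K\|_{(m)}=1$. In this proof $Q$ runs over $\W_m$, and $L=L_{m-1}$. The kernels
$$K_Q(x,y)=\tfrac12(\phi_Q(x)+\phi_Q(y))K(x,y)$$
are antisymmetric, are supported in $Q\times Q$, and add up to $K$. Put
$$\beta_Q=K_Q1=\tfrac12(\phi_QK1_Q+K\phi_Q).$$
These functions are uniformly bounded, $\beta_Q$ is supported in $Q$, and $\sum\beta_Q=K1$. By antisymmetry and (\ref{prod}),
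\begin{equation}\label{beta}
\int\beta_Q\,d\mu=0,\qquad\|\beta_Q\|+2^{j-m}O_j(\beta_Q)\lesssim\mu(Q)^{1/2},\quad j>m .
\end{equation}

Let $\pi(z)$ be the orthogonal projection of $\Rn$ onto $z^\perp$, and consider the matrix
$$M_Q=\int\pi(x_Q-y)\,L(x_Q,y)\,d\mu(y).$$
Given a unit vector $v$, choose $i$ with $|v_i|\ge1/\sqrt n$. If $\psi_i(z)\ne0$, then $|\pi(z)v|\ge|v_i|-|z_i|/|z|\ge1/(2\sqrt n)$. Since $\Phi_m(x_Q)>0$, the $i$-th term of $L(x_Q,\cdot)$ has integral at least $1$. Thus $v\cdot M_Qv\ge1/(4n)$. Define
$$\Lambda_Q(y)=L(x_Q,y)\,\pi(x_Q-y)\,M_Q^{-1}.$$
Then $\int\Lambda_Q\,d\mu$ is the identity matrix, and the range of $\Lambda_Q(y)$ is perpendicular to $x_Q-y$. Hence the kernels
\begin{align*}
Y(x,y)&=\sum_Q\Lambda_Q(y)\beta_Q(x),\\
Z(x,y)&=\sum_Q\big[(x-x_Q)\cdot\Lambda_Q(y)\beta_Q(x)\big]\frac{x-y}{|x-y|^2}
\end{align*}
satisfy $(x-y)\cdot Y=(x-y)\cdot Z$. Also $Y1=K1$, while $\int Y(x,y)\,d\mu(x)=0$ by (\ref{beta}). For any kernel $G$ write $G^a(x,y)=G(x,y)-G(y,x)$, and set
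$$X=K-Y^a,\qquad K'=Z^a .$$
The two identities in the statement are now clear. The estimates will follow from the next claim.

\medskip
{\em Claim. Let $N_Q(x,y)$, for $x\in2Q$ and $y\in\Rn$, be Lipschitz matrix functions with
$$|N_Q|+\ell_Q|\nabla_xN_Q|\le L(x_Q,y),\qquad|\nabla_yN_Q|\le|y-x_Q|^{-2}.$$
Then $G(x,y)=\sum_QN_Q(x,y)\beta_Q(x)$ satisfies $G^a\in\A_{m-1}$ and $\|G^a\|_{(m-1)}\le C$.}

\medskip
By (\ref{suppL}), on the support of $N_Q$ we have
\begin{equation}\label{far}
\ell_Q/\delta\le|y-x_Q|\le5\Phi_{m-1}(x_Q).
\end{equation}
So the claim applies to $Y/C$. It also applies to $Z/(C\delta)$, because of the extra factor $|x-x_Q|/|x-y|\lesssim\delta$. This gives $\|X\|_{(m-1)}\le C$ and $\|K'\|_{(m-1)}\le C\delta$, and we fix $\delta$ with $C\delta\le1/2$.

We turn to the claim. That $G^a\in\A_{m-1}$ follows from (\ref{far}) and $\ell_Q\le\delta\Phi_{m-1}(x_Q)$. Put $a_Q=\int L(x_Q,y)|f(y)|\,d\mu(y)$. Since $L$ is standard, (\ref{far}) and (\ref{max}) give
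$$a_Q\le\int L(x,y)|f(y)|\,d\mu(y)+CMf(x),\qquad x\in Q .$$
By Schur's test and bounded overlap, $\sum a_Q^2\,\mu(Q)\lesssim\|f\|^2$. Now $Gf=\sum u_Q\beta_Q$, where $u_Q(x)=\int N_Q(x,y)f(y)\,d\mu(y)$ satisfies $|u_Q|+\ell_Q|\nabla u_Q|\lesssim a_Q$ on $2Q$. By (\ref{nest}), a ball of $\W_j$, $j>m$, meets a bounded number of the $Q$. Thus (\ref{prod}) and (\ref{beta}) give
$$\|Gf\|\lesssim\|f\|,\qquad O_j(Gf)\lesssim2^{m-j}\|f\|,\quad j>m .$$

The transposed operator $G^t$ is bounded by duality. To estimate its oscillation, put
$$g=\sum_Q\frac{1_Q}{\mu(Q)}\int_Q|\beta_Q||f|\,d\mu,$$
omitting balls of measure zero. By (\ref{beta}), $\|g\|\lesssim\|f\|$. Let $P\in\W_j$, $j>m$, and suppose that $N_Q(x,y')\ne0$ for some $x$ and some $y'\in P$. Set $d=|y'-x_Q|\ge1000\,\ell_Q$. Then $\Phi_m(y')\le d/500$. Hence for all $x\in Q$ and $y\in P$ we have $|x-y|\approx d$, $|x-y|\ge\Phi_m(y)$ and $|N_Q(x,y)-N_Q(x,x_P)|\lesssim\ell_P/d^2$. It follows that, for $y\in P$,
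$$|G^tf(y)-G^tf(x_P)|\lesssim\ell_P\int_{|x-y|\ge\Phi_m(y)}\frac{g(x)}{|x-y|^2}\,d\mu(x)\lesssim\delta^{j-m}Mg(y).$$
So $O_j(G^tf)\lesssim2^{m-j}\|f\|$ for $j>m$. For $j=m$ the required bounds follow from $O_m(\cdot)\lesssim\|\cdot\|$. \qed

\medskip
{\em Proof of Proposition \ref{kernel}.} Put $S_{N-1}=R_{N-1}$. For $m=N-1,\dots,1$, apply Lemma \ref{transfer} to $S_m$, call the resulting kernels $X^{(m-1)}$ and $S_m'$, and set $S_{m-1}=R_{m-1}+S_m'$. By (\ref{Rm}) and induction, $\|S_m\|_{(m)}\le C$ and $\|X^{(m)}\|_{(m)}\le C$. By (\ref{total}), the kernel
$$X=S_0+\sum_{m=0}^{N-2}X^{(m)}$$
satisfies $(x-y)\cdot X=1$ on the support of $\mu$.

Let $P\in\W_j$ and $x\in B(x_P,\ell_P)$. Since $X^{(j)}\in\A_j$ and $X^{(j)}1=0$, we have $X^{(j)}f(x)=X^{(j)}((f-a)1_P)(x)$ for every constant $a$. Summing over $P$ gives $\|X^{(j)}f\|\lesssim O_j(f)$. Therefore each component satisfies
$$\|X_i^{(j)}X_i^{(m)}\|\lesssim2^{m-j},\qquad j>m .$$
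The components are skew-adjoint, so both hypotheses of the Cotlar--Stein lemma hold, and $\|X\|\le C$. \qed

\section{Proof of the Theorem.}

Let $E'$ be the spectral measure of $\tau'$ and put $V_j=T_j-T_j'$. By Duhamel's formula, $\|e^{i\xi\cdot\tau}-e^{i\xi\cdot\tau'}\|_1\le\sum|\xi_j|\|V_j\|_1$. Hence $f(\tau)-f(\tau')$ is of trace class for $f\in C_c^\infty(\Rn)$. For $v\in H$ let $\Pi_v$ be the projection onto the cyclic subspace of $v$ for $\tau$, and for Borel sets $U$ put
$$\kappa_v(U)=\sum_j\|E'(U)V_jE(U)\Pi_v\|_1 .$$
This is an increasing function of $U$.

\begin{lemma}\label{key}
If $\mu_v(B(x,r))\le\theta r$ for all $x$ and $r$, then for every Borel set $U$,
$$\|E'(U^c)E(U)v\|^2\le C\theta\,\kappa_v(U).$$
\end{lemma}

{\em Proof.} By inner regularity we may assume that $U$ is compact. Let $\mu$ be the restriction of $\mu_v$ to $U$, and let $J:L^2(\mu)\to H$ be the isometry $Jg=g(\tau)E(U)v$. Take $f\in C_c^\infty$ with $0\le f\le1$ and $f=1$ on $U$. The operator
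$$A=J^*(I-f(\tau'))J=J^*(f(\tau)-f(\tau'))J$$
is of trace class, and $[A,x_j]=-J^*[f(\tau'),V_j]J$. By Theorem \ref{comm},
$$\langle A1,1\rangle=\sum_j\tr(A[x_j,X_j])=\sum_j\tr([A,x_j]X_j)\le C\theta\sum_j\|J^*f(\tau')V_jJ\|_1 .$$
Now let $f\to1_U$ pointwise. Then $f(\tau')\to E'(U)$ strongly, and so $f(\tau')V_j\to E'(U)V_j$ in trace norm. \qed

\medskip
Besov graphs enter through a theorem of Peller (\cite{P}, Chapter 6). {\em For a compactly supported Lipschitz function $\varphi$ on $\R$, the divided difference $(\varphi(s)-\varphi(t))/(s-t)$ is the kernel of a trace class operator on $L^2(\R)$ if and only if (\ref{besov}) holds.} We need a version for subsets of the line.

Say that a function of two variables is {\em factorable} if it has the form $\langle g(s),h(t)\rangle$, with $g,h$ bounded Borel maps into $\ell^2$. Direct sums and tensor products show that factorable functions form a Banach algebra under the norm $\inf\,\sup|g|\,\sup|h|$.

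\begin{lemma}\label{ext}
Let $F\subset\R$ be a compact set of positive measure and $\varphi:F\to\R^{n-1}$. Suppose that each component satisfies $\varphi_i(s)-\varphi_i(t)=(s-t)a_i(s,t)$ with $a_i$ factorable. Then the graph of $\varphi$ meets some Besov graph in a set of positive length.
\end{lemma}

{\em Proof.} Constants here may depend on $\varphi$. By the density theorem and Egorov's theorem there is a compact $F_0\subset F$ of positive measure with this property: for $x\in F_0$ and $r\le\operatorname{diam}F_0$, the set $F$ meets every subinterval of $[x-r,x+r]$ of length $r/10$. Let $\Delta$ be the convex hull of $F_0$. In each component $(p,p+d)$ of $\Delta\setminus F_0$, choose a point of $F$ within $2^{-k}d/10$ of $p+2^{-k}d$ for each $k\ge1$, and one within $2^{-k}d/10$ of $p+d-2^{-k}d$ for each $k\ge2$. Adding these points to $F_0$ gives a compact set $F_1\subset F$.

Every component $G$ of $\Delta\setminus F_1$, which we call a gap, satisfies $|G|\approx\dist(G,F_0)$. Let $I$ denote linear interpolation from $F_1$ to $\Delta$, and put $\omega_G(s)=|G|/(|G|+\dist(s,G))$. We shall use two consequences.
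\begin{itemize}
\item[(i)] A point of $F_1$ which is not an endpoint of $G$ is at distance $\gtrsim|G|$ from $G$.
\item[(ii)] $I\omega_G\lesssim\omega_G$. Indeed, if $\alpha$ is an endpoint of a gap $G'$, then $|G'|\lesssim|G|+\dist(\alpha,G)$.
\end{itemize}

Fix $i$, put $\psi=I\varphi_i$, and let $a$ be the divided difference of $\psi$, with $a(s,s)=a_i(s,s)$ for $s\in F_1$. Then $a$ is bounded. We claim that it defines a trace class operator on $L^2(\Delta)$.

For a gap $G=(\alpha,\beta)$ put $p_G(s)=1_G(s)(s-\alpha)(\beta-s)/|G|$. Let $I_s$ and $I_t$ denote interpolation in the first and second variable. A direct computation gives $a=I_sa+b$, where
$$b(s,t)=\frac{p_G(s)}{s-t}\,\big(a(\beta,t)-a(\alpha,t)\big),\qquad s\in G,\ t\notin G,$$
and $b=0$ for the other pairs $(s,t)$. In the same way $a=I_ta+b'$, with the roles of the variables exchanged. Thus
$$a=I_sI_ta+I_sb'+b .$$

The first term is factorable, hence of trace class. The part of $b$ with $s\in G$ is a restriction of the divided difference of $p_G$, multiplied by a bounded function of $t$. By Peller's theorem and scaling, its trace norm is $\lesssim|G|$. Finally, (i) gives
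$$|b'(s,t)|+|G|\,|\partial_tb'(s,t)|\lesssim\omega_G(s),\qquad s\in F_1,\ t\in G;$$
if $s$ is an endpoint of $G$, note that $p_G(t)/(t-s)$ is affine on $G$. By (ii), $I_sb'$ satisfies the same bound for all $s\in\Delta$. Give the Sobolev space $H^1(G)$ the norm $(\int|f|^2+|G|^2|f'|^2)^{1/2}$. Integration of $I_sb'$ in $s$ then defines an operator from $L^2(\Delta)$ to $H^1(G)$ with Hilbert--Schmidt norm $\lesssim|G|$. The inclusion of $H^1(G)$ in $L^2(G)$ is Hilbert--Schmidt, with norm independent of $G$. So the part of $I_sb'$ with $t\in G$ has trace norm $\lesssim|G|$. Summing over $G$ proves the claim.

Take a smooth $\zeta$, supported in the interior of $\Delta$ and equal to $1$ on a subset of $F_0$ of positive measure. The divided difference of $\zeta^2\psi$ is
$$\frac{\zeta(s)-\zeta(t)}{s-t}\,\big((\zeta\psi)(s)+(\zeta\psi)(t)\big)+\zeta(s)a(s,t)\zeta(t),$$
which is of trace class on $L^2(\R)$. By Peller's theorem $\zeta^2\psi$ satisfies (\ref{besov}). Since $F_1$ and $\zeta$ do not depend on $i$, the lemma follows. \qed

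\medskip
Let ${\cal D}_l$ be the partition of $\Rn$ into dyadic cubes of side $2^{-l}$.

\begin{lemma}\label{diag}
If $v\in H_0(\tau)$, then $\sum_{Q\in{\cal D}_l}\kappa_v(Q)\to0$ as $l\to\infty$.
\end{lemma}

{\em Proof.} Let $\lambda$ be a finite measure with respect to which $E$ and $E'$ are absolutely continuous. Embed $H$ in $L^2(\lambda;\ell^2)$ so that $T_j'$ becomes $x_j$. Identify $\Pi_vH$ with $L^2(S,\lambda)$, where $S=\{d\mu_v/d\lambda>0\}$, so that $T_j$ becomes $x_j$. The inclusion of $\Pi_vH$ in $H$, extended by zero, is then an operator $J:L^2(\lambda)\to L^2(\lambda;\ell^2)$, and $V_j\Pi_v$ corresponds to $B_j=Jx_j-x_jJ$.

Being of trace class, $B_j$ has an $\ell^2$-valued kernel
$$B_j(x,y)=\sum_mp_{jm}(x)\overline{q_{jm}(y)},\qquad\sum_m\big(\|p_{jm}\|^2+\|q_{jm}\|^2\big)<\infty,$$
where $p_{jm}\in L^2(\lambda;\ell^2)$ and the scalar functions $q_{jm}$ vanish off $S$. The expression $x_iB_j-B_jx_i$ is symmetric in $i$ and $j$. Therefore
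\begin{equation}\label{par}
(x_i-y_i)B_j(x,y)=(x_j-y_j)B_i(x,y)\qquad\lambda\times\lambda\mbox{-a.e.}
\end{equation}
The series also defines $B_j(x,x)$ for $\lambda$-almost all $x$, and
$$\lim_{l\to\infty}\sum_{Q\in{\cal D}_l}\|1_QB_j1_Q\|_1=\int|B_j(x,x)|\,d\lambda(x).$$
Indeed, this is clear for finite sums of products of dyadic step functions. Adding a term $p\bar q$ changes the sum and the integral by at most $\|p\|\|q\|$, so the general case follows by approximation. It remains to prove that $B_j(x,x)=0$ almost everywhere.

Suppose not, for some $j$. Take a coordinate of $\ell^2$ in which $B_j(x,x)$ is non-zero on a set of positive measure. The corresponding coordinates of the $B_i$ have the form $b_i(x,y)=\langle g_i(x),h_i(y)\rangle$ with $g_i,h_i\in L^2(\lambda;\ell^2)$. By Lusin's theorem there is a compact $S_0\subset S$ of positive measure on which all $g_i,h_i$ are continuous and $b_j(x,x)\ne0$. We may assume that $S_0$ is the support of $\lambda|_{S_0}$. Then (\ref{par}) holds for the $b_i$ everywhere on $S_0\times S_0$.

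Replace $S_0$ by its intersection with a small closed ball centered at a point $x^0\in S_0$. Then $b_j-b_j(x^0,x^0)$ has small factorable norm, and so $1/b_j$ is factorable. Thus
$$x_i-y_i=(x_j-y_j)\,\frac{b_i(x,y)}{b_j(x,y)},\qquad x,y\in S_0,$$
with factorable quotients. In particular $S_0$ is a Lipschitz graph over a subset of the $j$-th axis. The measure $\mu_v|_{S_0}$ is non-zero and absolutely continuous with respect to the finite measure $\Ha|_{S_0}$. Shrinking $S_0$, we may assume that the two are equivalent. By Lemma \ref{ext}, $\mu_v$ charges a Besov graph, which is a contradiction. \qed

\medskip
{\em Proof of the Theorem.} We begin with (b). Consider the contractions
$$W^{(l)}=\sum_{Q\in{\cal D}_l}E'(Q)E(Q).$$
Let $v\in H_0(\tau)$. The set where $\sup_r\mu_v(B(x,r))/r=\infty$ has zero length (\cite{Ma}, Theorem 6.9), and so it is $\mu_v$-null. Hence $v$ is a limit of vectors $E(U)v$ whose spectral measures have linear growth. All the operators involved are contractions, so we may assume that $\mu_v(B(x,r))\le\theta r$. Put $\kappa(Q)=C\theta\kappa_v(Q)$, with $C$ as in Lemma \ref{key}. By Lemma \ref{diag},
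$$\ep_l^2=\sum_{Q\in{\cal D}_l}\kappa(Q)\to0 .$$

Let $Q\in{\cal D}_l$ and $w=u(\tau)E(Q)v$, with $u$ Borel and $|u|\le1$. Since $\mu_w\le\mu_v$ and $\Pi_w\le\Pi_v$, Lemma \ref{key} gives $\|E'(U^c)E(U)w\|^2\le\kappa(Q)$ for all Borel $U\subset Q$. Fix $l'\ge l$. Let $U$ be a random union of cubes of ${\cal D}_{l'}$ contained in $Q$, each chosen independently with probability $1/2$. Then
$$w-W^{(l')}w=E'(Q^c)w+4\,{\mathbb E}\big[E'(Q\setminus U)E(U)w\big],$$
and so
\begin{equation}\label{loc}
\|w-W^{(l')}w\|^2\le25\,\kappa(Q).
\end{equation}
Taking $u=1$ we obtain
$$\|W^{(l)}v-W^{(l')}v\|^2=\sum_{Q\in{\cal D}_l}\|E'(Q)(I-W^{(l')})E(Q)v\|^2\le25\,\ep_l^2 .$$
Also $\|W^{(l)}v\|^2\ge\|v\|^2-\ep_l^2$, by Lemma \ref{key}. Therefore $W^{(l)}$ converges strongly on $H_0(\tau)$ to an isometry $W$. We have $WE(Q)=E'(Q)W$ for dyadic cubes, and hence $Wu(\tau)=u(\tau')W$ for all bounded Borel $u$. Moreover (\ref{loc}) holds with $W$ in place of $W^{(l')}$.

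Now let $u_m$ be as in (b). Fix $l$ and $\ep>0$. Choose compact sets $C_Q\subset Q$, $Q\in{\cal D}_l$, finitely many of them non-empty, with $\|v-E(\cup\,C_Q)v\|\le\ep$. Choose $f_Q\in C_c^\infty$ with disjoint supports, $0\le f_Q\le1$ and $f_Q=1$ on $C_Q$. The vectors $w_{m,Q}=u_m(\tau)E(C_Q)v$ tend weakly to $0$. By compactness,
$$(I-f_Q(\tau'))w_{m,Q}=(f_Q(\tau)-f_Q(\tau'))w_{m,Q}\to0$$
in norm, while $f_Q(\tau')Ww_{m,Q}=Ww_{m,Q}$. So, up to errors tending to $0$, the vectors $(I-W)w_{m,Q}$ lie in the mutually orthogonal ranges of the $f_Q(\tau')$. By (\ref{loc}),
$$\limsup_{m\to\infty}\|(I-W)u_m(\tau)v\|\le5\ep_l+2\ep .$$
The left hand side is therefore $0$. Since
$$u_m(\tau')^*u_m(\tau)v-Wv=u_m(\tau')^*(I-W)u_m(\tau)v,$$
the convergence asserted in (b) follows.

We next prove (a), and with it the first sentence of (b). Let $\sigma$ be a finite measure equivalent to the spectral measure of $\tau$ on $H_{ac}(\tau)$. Let $\Gamma$ be a countable union of Besov graphs with maximal $\sigma$ measure. Then
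$$H_{ac}(\tau)=H_0(\tau)\oplus E(\Gamma)H_{ac}(\tau).$$
The measure $\sigma$ has no atoms, and the graphs have tangents almost everywhere. By Fubini's theorem, almost every $e$ has these two properties:
\begin{itemize}
\item $e\cdot(x-y)\ne0$ for $\sigma\times\sigma$-almost all $(x,y)$;
\item on each of the graphs, $e$ is perpendicular to the tangent only on a set of zero length.
\end{itemize}

Let $v\in H_0(\tau)$. By the first property, the image of $\mu_v$ under $x\mapsto e\cdot x$ has no atoms. By Wiener's theorem and the separability of $L^1(\mu_v)$, there is a set of $t>0$ of density one along which $e^{-ite\cdot x}\to0$ weak$^*$ in $L^\infty(\mu_v)$. So the convergence just proved gives (\ref{wave}) with $W_ev=Wv$.

Let $v\in E(\Gamma)H_{ac}(\tau)$. By the second property and the area formula, $v$ belongs to the absolutely continuous subspace of $e\cdot\tau$. The classical Kato--Rosenblum theorem then shows that $e^{ite\cdot\tau'}e^{-ite\cdot\tau}v$ has a limit $W_ev$. Since $e^{-ite\cdot\tau}v\to0$ weakly and $V_j$ is compact,
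$$W_eT_jv-T_j'W_ev=\lim_{t\to\infty}e^{ite\cdot\tau'}V_je^{-ite\cdot\tau}v=0 .$$

Thus (\ref{wave}) defines an isometry $W_e$ on $H_{ac}(\tau)$ which intertwines $\tau$ and $\tau'$. It preserves spectral measures, so its range lies in $H_{ac}(\tau')$. For almost every $e$ we also have the operator $W_e'$ obtained by exchanging $\tau$ and $\tau'$. From
$$\|e^{ite\cdot\tau'}e^{-ite\cdot\tau}v-W_ev\|=\|v-e^{ite\cdot\tau}e^{-ite\cdot\tau'}W_ev\|$$
we get $W_e'W_e=I$, and by symmetry $W_eW_e'=I$. This proves (a).

It remains to prove (c). After an isometry of $\Rn$, the measure $\mu_v$ is equivalent to length on a set $S=\{(s,\varphi(s)):s\in F\}$, where $F\subset\R$ is compact, $|F|>0$, and $\varphi$ is as in (\ref{besov}). Identify $E(S)\Pi_vH$ with $L^2(F)$. Let $A$ be the compression to $L^2(F)$ of the Fourier multiplier $\operatorname{sign}\xi$, extended by zero to $H$. Its kernel is a multiple of $1/(s-t)$. So $[A,T_1]$ has rank one, and the other $[A,T_j]$ are of trace class by Peller's theorem. Hence $\tau'=e^{iA}\tau e^{-iA}$ is a trace class perturbation of $\tau$.

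Put $u_m^\pm=e^{\pm imx_1}$ on $S$. Off $S$, let $u_m^\pm$ be any sequence of functions of modulus one tending to $0$ weak$^*$; one exists because $\mu_v$ has no atoms. On $L^2(F)$ we have $e^{\mp ims}Ae^{\pm ims}\to\pm I$ strongly. Therefore
$$u_m^\pm(\tau')^*u_m^\pm(\tau)v\to e^{iA}\big(e^{\mp i}E(S)v+E(S^c)v\big).$$
The two limits are different, and alternating the signs gives a divergent sequence. \qed

\medskip
{\em Proof of Corollary \ref{class}.} The conditions are necessary by (a) and the invariance of the essential spectrum.

For the converse we use Voiculescu's absorption theorem (\cite{V1}, Section 2). Let $\rho=(\rho_j)$ be a commuting tuple whose spectrum is contained in the essential spectrum of $\tau$. Suppose that there are finite rank positive contractions $A_l\to I$ strongly with $\|[A_l,\rho_j]\|_1\to0$ for all $j$. The theorem says that $\tau\oplus\rho$ is then unitarily equivalent to $\tau$ up to a perturbation of arbitrarily small trace norm. We write $\tau\oplus\rho\sim\tau$.

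Let $\tau_s$ and $\tau_s'$ be the restrictions of $\tau$ and $\tau'$ to the complements of $H_{ac}(\tau)$ and $H_{ac}(\tau')$. Each is a direct sum of coordinate tuples on spaces $L^2(\mu)$, with $\mu$ supported on a compact set of zero length. Partition such a set into finitely many pieces with sum of diameters at most $\ep$. The corresponding conditional expectation $A$ satisfies $\|[A,x_j]\|_1\le2\ep$, and tends strongly to $I$ as $\ep\to0$. So the absorption theorem applies to $\tau_s$ and $\tau_s'$, and
$$\tau\sim\tau\oplus\tau_s'\cong\tau'\oplus\tau_s\sim\tau' .\eqno\qed$$

\medskip
{\bf Remark.} A classification allowing isolated eigenvalues would have to decide whether the eigenvalues of two normal matrices $A$, $B$ can be matched with total displacement at most $C\|A-B\|_1$, with $C$ independent of the size of the matrices. We do not settle that question.

\end{document}
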